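\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\dd{\mathsf{d}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ann{\mathrm{Ann}}
\newcommand\Circ{\mathrm{Circ}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
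\newcommand\RSW{\textup{\textsc{Rsw}($\rho$,$\delta$)}}
\newcommand\Unif{\textsc{Unif}}

\begin{document}

\title[Strong RSW estimates on arbitrary planar graphs]{Strong RSW estimates for the random cluster model with $q\le 2$ on arbitrary planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random cluster model with $q\in[1;2]$ on an arbitrary planar graph with arbitrary edge weights. We prove that a lower bound on the probability of open circuits in annuli, valid above a local mesh size, implies `strong' RSW: with uniformly positive probability, a macroscopic cluster gets within a few mesh sizes of a free boundary, however rough. No symmetry, bounded geometry, or estimate for the dual model is needed. For $q=2$ this extends a theorem of Chelkak and Wei from s-embeddings with uniformly bounded geometry to all planar Ising models that have circuits in annuli. The range of $q$ is optimal: for each $q>2$ the statement is false.
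\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and related works}
Crossing estimates for the planar random cluster (or FK) model come in two strengths. The usual RSW estimate says that an annulus with free boundary conditions contains an open circuit with probability bounded from below. Such a circuit may stay far from the boundary. The `strong' RSW estimate says that clusters also reach a free boundary, whatever its shape. This is what one needs when the boundary has been produced by exploring another cluster, for instance in the study of arm events and of loop ensembles.

For the critical FK-Ising model ($q=2$) on~$\Z^2$, straight boundaries were treated by Duminil-Copin, Hongler and Nolin~\cite{DHN}, and rough ones by Chelkak, Duminil-Copin and Hongler~\cite{CDH}. Building on~\cite{DST}, Duminil-Copin, Manolescu and Tassion~\cite{DMT} covered all $q\in[1;4)$ on~$\Z^2$ by combining a first moment estimate with an induction over scales.

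Irregular Ising models can be studied through the s-embeddings of Chelkak~\cite{Che}. In this framework Mahfouf~\cite{Mah} proved the usual RSW estimate under mild assumptions and raised the problem of upgrading it to the strong one. The work closest to ours is that of Chelkak and Wei~\cite{CW}. They obtained the strong estimate for s-embeddings with the property~\Unif, which means that all edge lengths are comparable and all angles are bounded from below.

All these proofs use a fermionic or parafermionic observable, and hence an exact relation between the weights and the way the graph is drawn. We show that for $q\le 2$ no such relation is needed, because the strong estimate is a consequence of the usual one on every planar graph. We also show that $q=2$ is the last value for which this is true.

\subsection{Definition of the model and main results}
A \emph{weighted plane graph} $G$ is a graph drawn in~$\C$ without crossings, with polygonal arcs as edges, together with weights $p_e\in[0;1]$. We require that each bounded set meets finitely many vertices and edges. Let $q\ge1$. On a finite graph~$H$, the random cluster measure $\PP_H$ gives a set $\omega$ of open edges a probability proportional to
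\[
q^{\#\mathrm{clusters}}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e).
\]
For a bounded set $U\subset\C$, we write $\PP^0_U$ for this measure on the graph formed by the vertices and edges of~$G$ contained in~$U$. The notation $A\leftrightarrow B$ means that a path of open edges joins a vertex in~$A$ to a vertex in~$B$.

Let $B(z,r)$ be the open disc, $B_r:=B(0,r)$, and $\Ann(z,r):=B(z,r)\smallsetminus\overline{B(z,\frac12r)}$. Denote by $\Circ(z,r)$ the event that $\Ann(z,r)$ contains an open circuit surrounding~$z$. Our only hypothesis involves a number $\rho\in(0;1)$ and a $10^{-3}$-Lipschitz function $\delta:\C\to(0;+\infty)$, the \emph{local mesh size}. The reader may think of $\delta$ as a constant.

\begin{assumption}[\RSW]
One has $\PP^0_{\Ann(z,r)}[\Circ(z,r)]\ge\rho$ for all $z\in\C$ and all $r\ge\delta(z)$.
\end{assumption}

This assumption gives no information below the scale~$\delta$, where the edge weights can be arbitrarily small. We therefore measure contact with the boundary of a domain~$\cD$ on that scale, and set
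\[
\partial^\delta\cD:=\{\text{vertices}\ v\in\cD\ \text{such that}\ \dist(v,\partial\cD)\le100\,\delta(v)\}.
\]

\begin{theorem}\label{thm:main}
For all $q\in[1;2]$ and $\rho\in(0;1)$ there is $p_*=p_*(\rho,q)>0$ with the following property. Let a weighted plane graph satisfy \RSW, and let $\cD\ni0$ be a bounded simply connected domain with $R:=\dist(0,\partial\cD)>50\,\delta(0)$. Then
\begin{equation}\label{eq:main}
\PP^0_{\cD\cap B_{3R}}\big[B_{\frac12R}\leftrightarrow\partial^\delta\cD\big]\,\ge\,p_*\,.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:sharp}
For each $q>2$ there is $\rho\in(0;1)$ such that the infimum of the left-hand side of~\eqref{eq:main}, over all graphs, functions~$\delta$ and domains allowed in Theorem~\ref{thm:main}, is zero.
\end{theorem}

As on the square lattice, Theorem~\ref{thm:main} gives crossing estimates in terms of the extremal length~$\mathrm{EL}$. A \emph{quad} $(\cD;a,b,c,d)$ is a bounded simply connected domain with four marked boundary points (prime ends).

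\begin{corollary}[`strong' RSW]\label{cor:quads}
Let $q\in[1;2]$ and let \RSW\ hold with a constant~$\delta$. For each $M\ge1$ there are $L=L(M)$ and $p_0=p_0(M,\rho,q)>0$ with the following property. Suppose that a quad satisfies $\mathrm{EL}_\cD[(ab),(cd)]\le M$ and that all curves joining $(ab)$ to $(cd)$ in~$\cD$ have length at least~$L\delta$. Then, with $\PP^0_\cD$-probability at least~$p_0$, some cluster comes within distance $100\,\delta$ of both $(ab)$ and $(cd)$, the distances being measured inside~$\cD$.
\end{corollary}

By monotonicity, the same lower bounds hold for all boundary conditions.

We now specialize to the FK-Ising model on a proper s-embedding~$\mathcal S$ of the plane with origami map~$\mathcal Q$; see~\cite{Che,CW} for these notions. The assumption \textsc{Lip}($\kappa,\delta_0$), where $\kappa<1$, says that $|\mathcal Q(v')-\mathcal Q(v)|\le\kappa|\mathcal S(v')-\mathcal S(v)|$ whenever $|\mathcal S(v')-\mathcal S(v)|\ge\delta_0$. The assumption \textsc{ExpFat}($\delta_0,\delta_1$), where we take $\delta_1\ge\delta_0$, says that the tiles of inradius less than $\delta_0e^{-\delta_1/\delta_0}$ form connected components of diameter at most~$\delta_1$.

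Under these two assumptions, Mahfouf~\cite{Mah} proved that each translate of the annulus $[-3\ell;3\ell]^2\smallsetminus(-\ell;\ell)^2$ with $\ell\ge C(\kappa)\delta_1$ and free boundary conditions contains an open circuit with probability at least $c(\kappa)>0$. The same holds for the dual model. Gluing a bounded number of such circuits by the FKG inequality gives \RSW, and we obtain the following.

\begin{corollary}\label{cor:semb}
On each s-embedding that satisfies \textup{\textsc{Lip}($\kappa,\delta_0$)} and \textup{\textsc{ExpFat}($\delta_0,\delta_1$)}, the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:quads} hold for the FK-Ising model and for its dual, with $\rho$ and $\delta/\delta_1$ depending on~$\kappa$ only.
\end{corollary}

\begin{remark}
This contains~\cite[Theorem~1.2]{CW}, which asserts that under \Unif\ the disc $B_{\frac12R}$ is connected inside $B_{5R}$ to the boundary of a discrete domain with probability bounded from below. Indeed, under \Unif\ the mesh size is a constant, the weights are bounded from below, and $\partial^\delta\cD$ lies within a bounded graph distance~$K$ of~$\partial\cD$. Explore the clusters of $B_{\frac12R}$ in $B_{3R}$ edge by edge, and stop at the first vertex that is within graph distance~$K$ of~$\partial\cD$. The edges of a shortest path from this vertex to~$\partial\cD$ are unexplored, so they are all open with probability bounded from below. If $R\le50\,\delta$, one simply opens a path of bounded length.
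\end{remark}

\begin{remark}
The graph constructed for Theorem~\ref{thm:sharp} has a non-constant mesh size, and its dual does not satisfy RSW. We do not decide whether the implication can be rescued for some $q>2$ by requiring a constant~$\delta$ or dual circuits. Also, our proof does not give a constant $p_*$ that is uniform as $q\downarrow1$.
\end{remark}

\subsection{Organization of the paper and key ingredients of the proof}
The induction over scales is due to~\cite{DMT} and is also used in~\cite{CW}. Its input is that the expected number of small boxes near the boundary that are connected to the bulk becomes large as the boxes shrink. Our contribution is a new way of obtaining this input.

If the boundary were wired, it would be reached with probability bounded from below. For $q\le2$, the probability of reaching a wired set is a subadditive function of this set, so the expected number of boxes is bounded from below as well. This is not yet enough. The key step is a \emph{screening inequality} for planar graphs: subadditivity improves by a constant factor for each part of the boundary that is likely to be covered by an open arch. A typical box gains this factor on a positive proportion of scales, which makes the first moment grow polynomially.

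Both inequalities are stated in Section~\ref{sec:tools}, and their proofs are postponed until Section~\ref{sec:proofs}. Theorem~\ref{thm:main} and Corollary~\ref{cor:quads} are derived from them in Section~\ref{sec:renorm}. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}. It rests on the fact, known from the work of H\"aggstr\"om~\cite{Hag}, that for $q>2$ the wired model on a tree percolates earlier than the free one. Elementary geometric arguments are collected in the Appendix.

\section{Wired sets and chains of circuits}\label{sec:tools}

\subsection{Subadditivity and screening}
Let $H$ be a finite graph and $A$ a set of its vertices. We denote by $\PP^A_H$ the measure with $A$ wired, that is, the one in which all clusters meeting~$A$ are counted as one. Wirings are never used as parts of open paths.

We use the following standard facts without further comment; see~\cite{Gri}. These measures satisfy the FKG inequality, and they increase stochastically when edges or wirings are added. Given the state of the edges outside a subgraph, the law inside it is a random cluster measure whose wirings involve only the vertices shared with the rest of the graph. In particular, each edge is open with conditional probability at least~$p_e/q$.

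For a vertex $x$ of $H$, set
\[
m_x(A):=\PP^A_H[x\leftrightarrow A],\qquad m_x(\varnothing):=0.
\]

\begin{proposition}\label{prop:subadd}
If $1<q\le2$, then $m_x(A\cup B)\le m_x(A)+m_x(B)$ for all $A$ and~$B$.
\end{proposition}
\begin{proof} See Section~\ref{subsec:ghs}. \end{proof}

For $q=2$ this is a classical consequence of the Griffiths--Hurst--Sherman (GHS) inequality~\cite{GHS}.

Assume now that $H$ is drawn in a closed topological disc and that $x$ lies on its boundary. The other vertices on the boundary are linearly ordered by going around the disc starting from~$x$. For a set $V$ of such vertices, let $V_{<u}$ and $V_{>u}$ be its parts that precede and follow~$u$.

\begin{proposition}[screening]\label{prop:screen}
Let $1<q\le2$ and $\beta>0$. Let $U$ and $V$ be disjoint sets of boundary vertices other than~$x$, such that $\PP_H^V[V_{<u}\leftrightarrow V_{>u}]\ge\beta$ for each $u\in U$. Then
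\[
m_x(U\cup V)\,\le\,m_x(V)+\big(1-\tfrac{q-1}q\beta\big)\,m_x(U).
\]
\end{proposition}
\begin{proof} See Sections~\ref{subsec:planar} and~\ref{subsec:screen}. \end{proof}

\subsection{Chains of circuits}
We need three simple consequences of \RSW.

\begin{lemma}\label{lem:chains}
Assume \RSW.

\textup{(i)} An edge that contains a point $z$ is contained in $B(z,\delta(z))$.

\textup{(ii)} If $|s'-s|\le0.01s$ and $0.6s\le|z'-z|\le0.9s$, then any two circuits realizing the events $\Circ(z,s)$ and $\Circ(z',s')$ intersect.

\textup{(iii)} Let $\gamma$ be a curve of length $|\gamma|$, let $t>0$, and set $s(z):=\max\{\delta(z),t\}$. Under the free measure in $\bigcup_{z\in\gamma}B(z,s(z))$, with probability at least $\rho^{1+2|\gamma|/t}$ there is a cluster that has a vertex in each of the discs $B(z,2s(z))$, $z\in\gamma$.
\end{lemma}
\begin{proof} See the Appendix. \end{proof}

\section{The renormalization argument}\label{sec:renorm}

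Throughout this section we assume \RSW\ and fix a bounded simply connected domain~$\cD$. Let $\dd(z):=\dist(z,\C\smallsetminus\cD)$, and call a point $z$ \emph{deep} if $\dd(z)>50\,\delta(z)$. Set $\cD_z:=\cD\cap B(z,3\dd(z))$. Let $\cE(z)$ be the event that some circuit realizing $\Circ(z,\frac12\dd(z))$ is connected to $\partial^\delta\cD$ inside~$\cD_z$. We will prove that
\begin{equation}\label{eq:goal}
\PP^0_{\cD_z}[\cE(z)]\,\ge\,p_*\quad\text{for all deep points $z$,}
\end{equation}
which implies Theorem~\ref{thm:main}.

The setup is invariant under similarities of the plane. When considering a given deep point, we may therefore assume that it is the origin and that
\begin{equation}\label{eq:norm}
\dd(0)=1,\qquad 1\in\partial\cD,\qquad\delta(0)<\tfrac1{50}.
\end{equation}
Let $\cT$ be the open $\frac1{10}$-neighborhood of the segment $[0;1]$. Apply Lemma~\ref{lem:chains}(ii) to the events $\Circ(\frac k{15},\frac1{10})$, $k=0,\dots,15$. The last of these circuits surrounds the point~$1$, so it is not contained in~$\cD$. Hence
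\begin{equation}\label{eq:tube}
\PP^0_\cT\big[\text{an open path meets both $\{\Re z\le-\tfrac1{20}\}$ and $\C\smallsetminus\cD$}\big]\,\ge\,\rho^{16}.
\end{equation}

This already settles the case $q=1$. Stop the path just before its first edge that is not contained in~$\cD$. By Lemma~\ref{lem:chains}(i), it then ends at a vertex of $\partial^\delta\cD$ outside~$B_{1/2}$. As the edges are independent for $q=1$, adding the event $\Circ(0,\frac12)$ gives~\eqref{eq:goal} with $p_*=\rho^{17}$. Until the end of Section~\ref{subsec:induction} we assume that $1<q\le2$.

\subsection{An inner polygon}\label{subsec:polygon}
Assume~\eqref{eq:norm}, and let $r:=3^{-n-2}$ with $n\ge6$. Call a closed square of the grid $r\Z^2$ \emph{good} if it lies in $[0;2]\times[-1;1]$ and $\dd\ge13r$ on it. Two squares are adjacent if they share a side. Let $\Omega_0$ be the union of the squares in the connected component of good squares that contains $[0;r]^2$.

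The open set $\{\dd<13r\}$ is connected and unbounded, so each square that is not good is connected to infinity through such squares. Therefore $\Omega_0$ is a closed Jordan polygon. Translate it by a vector of length less than~$\frac12r$, chosen so that the boundary of the resulting polygon~$\Omega$ meets the edges of~$G$ in finitely many points. The following properties are immediate from the construction.
\begin{enumerate}\renewcommand\theenumi{\alph{enumi}}
\item Each point of $\Omega$ is joined to the origin by a curve of length at most $5/r$ that lies in $B_{5/2}\cap\{\dd\ge12r\}$.
\item One has $12r\le\dd\le15r$ on $\partial\Omega\cap B(1,\frac12)$.
\item Inside $B_{1-16r}$, the polygon coincides with a half-plane $\{\Re z\ge x_0\}$, where $|x_0|<r$. Thus $X:=\partial\Omega\cap\overline{B_{1/8}}$ is a segment, and $\partial\Omega\cap\cT\subset X\cup B(1,\frac15)$.
\end{enumerate}

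\subsection{First moment estimate}
Set $\lambda:=1-\frac{q-1}{9q}\rho^{24}<1$.

\begin{proposition}\label{prop:first}
Assume~\eqref{eq:norm} and that all points of $\Omega$ are deep. Then there is a set $\cZ\subset\partial\Omega\cap B(1,\frac12)$ of at most $r^{-2}$ points, at distance at least $99r$ from each other, such that
\[
\sum_{z\in\cZ}\PP^0_{\cD_0}\big[B_{1/4}\leftrightarrow B(z,\tfrac14\dd(z))\big]\,\ge\,10^{-4}q^{-1}\rho^{18}\cdot\lambda^{-n}.
\]
\end{proposition}

\begin{proof}
Subdivide the edges of $G$ at their points lying on~$\partial\Omega$. One piece of each edge keeps the weight~$p_e$, and the other pieces get weight~$1$. This does not change the law of the connections between the original vertices. By Lemma~\ref{lem:chains}(i) and~(a), each edge of $G$ that meets $\Omega$ is contained in~$\cD_0$.

Let $H$ be the part of the subdivided graph that lies in~$\Omega$, with all vertices on~$X$ merged into one vertex~$x$. This graph is drawn in a closed disc with $x$ on the boundary. For a set $S\subset B(1,\frac12)$, let $V(S)$ be the set of vertices on $\partial\Omega\cap S$, and put $f(S):=m_x(V(S))$.

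\smallskip\noindent\emph{Step 1: the macroscopic scale.}
Let $V_0:=V(B(1,\frac15))$. By~(c), after its last visit to the line $\{\Re z=x_0\}$ the path in~\eqref{eq:tube} runs inside $\Omega$ from $X$ to~$V_0$. Under $\PP^0_\cT$, the edges outside $\Omega$ induce wirings only between vertices of $X\cup V_0$. Hence $\PP_H^{V_0\cup\{x\}}[x\leftrightarrow V_0]\ge\rho^{16}$. Detaching $x$ from the wired set changes probabilities by a factor of at most~$q$, so
\begin{equation}\label{eq:top}
f(B(1,\tfrac15))\,\ge\,q^{-1}\rho^{16}.
\end{equation}

\smallskip\noindent\emph{Step 2: the gain on one scale.}
Let $S\subset B(1,\frac12)$ be a half-open square of side $3s$, where $s\ge r$. Divide it into nine half-open squares $S_0,\dots,S_8$ of side~$s$, with $S_0$ in the center. We claim that
\begin{equation}\label{eq:gain}
f(S)\,\le\,\big(1-\tfrac{q-1}q\rho^{24}\big)f(S_0)+\sum_{i=1}^8f(S_i).
\end{equation}
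Put $U:=V(S_0)$ and $V:=V(S\smallsetminus S_0)$. By Propositions~\ref{prop:subadd} and~\ref{prop:screen}, it suffices to show that $\PP^V_H[V_{<u}\leftrightarrow V_{>u}]\ge\rho^{24}$ for each $u\in U$.

Since $u$ is deep, (b) gives $\delta(u)\le0.3r$, and hence $\delta\le\frac12s$ on~$S$. Place $24$ points, spaced by $\frac13s$ and including the corners, on the boundary of the square of side $2s$ concentric with~$S$. The discs of radius $\frac12s$ around these points lie in the open frame $F:=\operatorname{int}S\smallsetminus\overline{S_0}$. By Lemma~\ref{lem:chains}(ii), with $\PP^0_F$-probability at least $\rho^{24}$ the frame contains an open circuit surrounding~$S_0$.

Such a circuit separates $u$ from~$X$. As $\Omega$ is a closed topological disc, some component of the intersection of the circuit with $\Omega$ meets both arcs of $\partial\Omega\smallsetminus(X\cup\{u\})$. This component contains an open path of $H$ from $V_{<u}$ to~$V_{>u}$. Under $\PP^0_F$, the edges outside $\Omega$ induce wirings only between vertices of~$V$, so such a path is at least as likely under~$\PP^V_H$. This proves~\eqref{eq:gain}.

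\smallskip\noindent\emph{Step 3: iteration.}
Call the squares $r(k+[0;1)^2)$, $k\in\Z^2$, \emph{cells}. Choose $j$ uniformly at random in $\{0,\dots,3^n-1\}^2$, and tile the plane by the squares $rj+3^nr(k+[0;1)^2)$, $k\in\Z^2$, which have side~$\frac19$. The tiles that meet $B(1,\frac15)$ lie in $B(1,\frac12)$. Use subadditivity once, and then apply~\eqref{eq:gain} along $n$ successive subdivisions. This gives
\[
f(B(1,\tfrac15))\,\le\sum_{\text{cells}\ b\subset B(1,\frac12)}\big(1-\tfrac{q-1}q\rho^{24}\big)^{N(b)}f(b),
\]
where $N(b)$ is the number of subdivisions at which $b$ falls into the central square.

The position of a given cell in its tile is uniformly distributed, so $N(b)$ is binomial with parameters $n$ and~$\frac19$. Taking the expectation and using~\eqref{eq:top}, we get
\begin{equation}\label{eq:sum}
\sum_{\text{cells}\ b\subset B(1,\frac12)}f(b)\,\ge\,q^{-1}\rho^{16}\lambda^{-n}.
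\end{equation}

\smallskip\noindent\emph{Step 4: removing the wirings.}
For each cell in~\eqref{eq:sum} with $V(b)\ne\varnothing$, pick $z_b\in V(b)$. By~(b), we have $b\subset B(z_b,\frac18\dd(z_b))$. With $\PP^0_{\cD_0}$-probability at least $\rho^2$, both $\Circ(0,\frac14)$ and $\Circ(z_b,\frac14\dd(z_b))$ occur. Condition on the innermost circuits realizing these two events. They surround $X$ and~$b$, respectively.

Outside the two circuits, the conditional law is the random cluster measure in which each circuit is wired. It dominates the restriction to the same edges of the measure in $\cD_0$ in which $X$ and $V(b)$ are wired separately. Under the latter measure, $X$ is connected to $V(b)$ with probability at least~$f(b)$, and such a connection joins the two circuits. Therefore,
\[
\PP^0_{\cD_0}\big[B_{1/4}\leftrightarrow B(z_b,\tfrac14\dd(z_b))\big]\,\ge\,\rho^2f(b).
\]
Finally, split the cells into $10^4$ classes according to $k$ modulo~$100$. Let $\cZ$ consist of the points $z_b$ from the class that contributes most to~\eqref{eq:sum}.
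\end{proof}

\subsection{Induction over scales and the proof of Theorem~\ref{thm:main}}\label{subsec:induction}
This is a version of the renormalization step of~\cite{DMT}. Fix $n\ge6$ such that $10^{-4}q^{-1}\rho^{19}\lambda^{-n}\ge2$. With $r=3^{-n-2}$, set
\[
p_*:=\min\{r^4,\rho^{13/r^2}\}.
\]

\begin{proof}[Proof of the estimate~\eqref{eq:goal}]
The function $\delta$ is bounded from below on~$\cD$, so $\dd$ is bounded from below on deep points. We may thus use induction on $\lfloor\log_2\dd(z)\rfloor$. In the normalization~\eqref{eq:norm}, we have to prove~\eqref{eq:goal} for the origin, knowing it for all deep points with $\dd(z)\le\frac12$.

\smallskip\noindent\emph{Case 1: some point of $\Omega$ is not deep.}
Follow the curve provided by~(a) from the origin up to the first point $z^*$ that is not deep. Then $50\,\delta(z^*)=\dd(z^*)\ge12r$. Let $\gamma$ be this curve preceded by the segment from $\frac34$ to~$0$, so that $|\gamma|\le6/r$.

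Apply Lemma~\ref{lem:chains}(iii) with $t=r$. We have $s\le\frac1{10}\dd$ on~$\gamma$, so all the discs $B(z,s(z))$ lie in~$\cD_0$. The resulting cluster meets both $B_{1/4}$ and the complement of~$B_{1/2}$. It also has a vertex $v$ with $|v-z^*|<2s(z^*)\le10\,\delta(z^*)$, and then $\dd(v)\le60\,\delta(z^*)\le100\,\delta(v)$. Adding the event $\Circ(0,\frac12)$, we obtain
\[
\PP^0_{\cD_0}[\cE(0)]\,\ge\,\rho^{2+12/r^2}\,\ge\,p_*\,.
\]

\smallskip\noindent\emph{Case 2: all points of $\Omega$ are deep.}
Take $\cZ$ from Proposition~\ref{prop:first}. For $z\in\cZ$, let $\cA_z$ be the event that a circuit realizing $\Circ(0,\frac12)$ is connected to $B(z,\frac14\dd(z))$. By the FKG inequality and the choice of~$n$,
\[
\textstyle\sum_{z\in\cZ}\PP^0_{\cD_0}[\cA_z]\,\ge\,2.
\]
By~(b), the sets $\cD_z$, $z\in\cZ$, are disjoint subsets of~$\cD_0$, and the induction hypothesis gives $P_z:=\PP^0_{\cD_z}[\cE(z)]\ge p_*$.

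Take independent uniform random variables $\xi_e$ and $\xi_z$ on $[0;1]$, indexed by the edges in $\cD_0$ and by~$\cZ$. Sample $\omega\sim\PP^0_{\cD_0}$ edge by edge in a fixed order, declaring $e$ closed if $\xi_e$ is at most its conditional probability of being closed. Sample $\omega_z\sim\PP^0_{\cD_z}$ by the same rule, with the same order and the same variables. By monotonicity with respect to boundary conditions, $\omega$ and $\omega_z$ are increasing functions of~$\xi$, and $\omega_z\subset\omega$.

The events
\[
\cF_z:=\{\omega_z\in\cE(z)\}\cap\{\xi_z>1-p_*/P_z\}
\]
are independent and increasing in~$\xi$, and each has probability exactly~$p_*$. If $\omega\in\cA_z$ and $\cF_z$ occurs, then $\omega\in\cE(0)$, because the path in $\cA_z$ crosses the circuit in~$\cE(z)$. The Harris inequality for $\xi$ and inclusion--exclusion now give
\[
\PP^0_{\cD_0}[\cE(0)]\,\ge\,p_*\sum_{z\in\cZ}\PP^0_{\cD_0}[\cA_z]-\tfrac12|\cZ|^2p_*^2\,\ge\,2p_*-\tfrac12r^{-4}p_*^2\,\ge\,p_*\,.
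\]
This proves~\eqref{eq:goal}, and with it Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:quads}}
On $\Z^2$, a reduction of this kind is carried out in~\cite{DMT}. We give an argument that does not refer to a lattice.

Map the quad conformally onto a rectangle with $(ab)$ as its bottom side, and keep only a vertical sub-rectangle of extremal length~$M$. By monotonicity, it suffices to treat the corresponding smaller quad, so we assume that $\mathrm{EL}_\cD[(ab),(cd)]=M$. Let $\ell$, $\gamma$, $z_1$, $z_2$ and $K=K(M)$ be as in Lemma~\ref{lem:conformal}. Extending $\gamma$ by segments to the boundary points nearest to $z_1$ and $z_2$ gives a curve of length at most $3K\ell$ from $(ab)$ to~$(cd)$. If $L=300K$, it follows that $\delta\le\frac1{100}\ell$. In particular, $z_1$ and $z_2$ are deep.

The discs $B(z_1,\dd(z_1))$ and $B(z_2,\dd(z_2))$ are disjoint. Otherwise, if say $\dd(z_2)\le\dd(z_1)$, the broken line going from $z_1$ through $z_2$ to the boundary point nearest to $z_2$ would have to end on both $(ab)$ and~$(cd)$.

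Apply Lemma~\ref{lem:chains}(iii) to $\gamma$ with $t=\frac1{10}\ell$, together with~\eqref{eq:goal} and the FKG inequality. With probability at least $p_0:=p_*^2\rho^{1+20K}$, both $\cE(z_1)$ and $\cE(z_2)$ occur and some cluster meets both discs $B(z_i,\frac14\dd(z_i))$. This cluster contains the circuits appearing in $\cE(z_1)$ and~$\cE(z_2)$.

Let $v\in\partial^\delta\cD$ be a vertex provided by $\cE(z_1)$. Go from $z_1$ to the circuit, then along the open path to~$v$, and then straight to the nearest boundary point. This curve stays in $B(z_1,7\dd(z_1))$, so it ends on $(ab)$. Its last segment has length at most $100\,\delta$. The same argument applies to $z_2$ and~$(cd)$. \qed

\section{Proofs of Proposition~\ref{prop:subadd} and Proposition~\ref{prop:screen}}\label{sec:proofs}

In this section $1<q\le2$. All graphs are finite, multiple edges are allowed, and loops are discarded.

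\subsection{Red and blue clusters}
Sample $\omega\sim\PP_H$ and color each cluster independently, red with probability $1/q$ and blue otherwise. This is a well-known construction; see~\cite{CM,KW}. Let $\tau_x$ be the indicator that $x$ is red, and $\tau_A:=\prod_{x\in A}\tau_x$. Denote by $\mu_H$ the law of~$\tau$, and by $\mu^A_H$ this law conditioned on $\tau_A=1$. We write $A+y$ for $A\cup\{y\}$.

Given $\tau_A=1$, the configuration $\omega$ has law $\PP^A_H$, and the clusters not meeting $A$ are still colored independently. Hence
\begin{equation}\label{eq:red}
\mu^A_H(\tau_x)=\tfrac1q+\tfrac{q-1}q\,m_x(A),\qquad \mu^A_H(\tau_W)=\E^A_H\big[q^{-k(W,A)}\big],
\end{equation}
where $k(W,A)$ is the number of clusters that meet $W$ but not~$A$. This number is non-increasing in $\omega$ and in~$A$. Therefore,
\begin{equation}\label{eq:mono}
\mu^A_H(\tau_W)\ \text{does not decrease when $A$ or $H$ is enlarged.}
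\end{equation}

A pair $(\omega,\tau)$, with $\tau$ constant on clusters, has weight $(q-1)^{\#\mathrm{blue\ clusters}}\prod_{e\in\omega}v_e$, where $v_e:=p_e/(1-p_e)$. Here we assume that $p_e<1$; the two lemmas below extend to $p_e=1$ by continuity. This formula shows that under $\mu^A_H$ the colors in different components of $H-A$ are independent.

It also shows that an edge $e=ay$ with $a\in A$ and $y\notin A$ contributes the factor $1+v_e\tau_y$ to the weight of~$\tau$. In other words,
\begin{equation}\label{eq:mix}
\mu^A_H=(1-\alpha)\,\mu^A_{H-e}+\alpha\,\mu^{A+y}_{H-e},\qquad\text{where}\quad\frac\alpha{1-\alpha}=v_e\,\mu^A_{H-e}(\tau_y).
\end{equation}

For a law $\mu$ of $\tau$, let $C_\mu(x,u)$ be the covariance of $\tau_x$ and~$\tau_u$. Let $T_\mu(x_1,x_2,x_3)$ be the expectation of $\prod_{i=1}^3(\tau_{x_i}-\mu(\tau_{x_i}))$. The vertices need not be distinct. Suppose that $\nu=\mu(\,\cdot\,|\,\tau_y=1)$, and put $D(x):=\nu(\tau_x)-\mu(\tau_x)$. Then
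\begin{align}
C_\mu(x,y)&=\mu(\tau_y)\,D(x),\label{eq:C=D}\\
T_\mu(x,u,y)&=\mu(\tau_y)\,\big[C_\nu(x,u)-C_\mu(x,u)+D(x)D(u)\big].\label{eq:T=C}
\end{align}
For the mixture $\sigma=(1-\alpha)\mu+\alpha\nu$, expanding the products gives
\begin{align}
C_\sigma(x,u)&=(1-\alpha)C_\mu(x,u)+\alpha C_\nu(x,u)+\alpha(1-\alpha)D(x)D(u),\label{eq:Cmix}\\
T_\sigma&=(1-\alpha)T_\mu+\alpha T_\nu\label{eq:Tmix}\\
&\quad+\alpha(1-\alpha)\Big[\sum_{i=1}^3D(x_i)\,(C_\nu-C_\mu)(x_j,x_k)+(1-2\alpha)\prod_{i=1}^3D(x_i)\Big].\notag
\end{align}
In~\eqref{eq:Tmix}, each $T$ is evaluated at $(x_1,x_2,x_3)$, and $\{i,j,k\}=\{1,2,3\}$.

\subsection{An inequality of GHS type and the proof of Proposition~\ref{prop:subadd}}\label{subsec:ghs}
For $q=2$ the next lemma is the inequality of~\cite{GHS}. For $1<q<2$, a correlation inequality for the same coloring is proved in the recent preprint~\cite{Cont}, also by an induction that deletes and contracts edges at a root. We use the lemma only as a tool and claim no novelty for it. The proof is included for completeness.

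\begin{lemma}\label{lem:ghs}
One has $T_{\mu^A_H}(x_1,x_2,x_3)\le0$ for all $H$, $A$ and $x_1,x_2,x_3$.
\end{lemma}

\begin{proof}
We use induction on the number of edges. We may assume that no $x_i$ belongs to~$A$, as otherwise $T=0$. If no edge joins $A$ to its complement, then conditioning on $\omega$ gives
\[
T_{\mu^A_H}(x_1,x_2,x_3)=\tfrac1q\big(1-\tfrac1q\big)\big(1-\tfrac2q\big)\,\PP_{H-A}[x_1\leftrightarrow x_2\leftrightarrow x_3]\,\le\,0 .
\]
This is the only place where the condition $q\le2$ enters.

Otherwise, pick such an edge $e=ay$ and use~\eqref{eq:mix}, with $\mu=\mu^A_{H-e}$ and $\nu=\mu^{A+y}_{H-e}$. By induction, $T_\mu$ and $T_\nu$ are non-positive for all triples. So~\eqref{eq:T=C} gives $(C_\nu-C_\mu)(x_j,x_k)\le-D(x_j)D(x_k)$. Since $D\ge0$ by~\eqref{eq:mono}, the bracket in~\eqref{eq:Tmix} is at most $(-2-2\alpha)\prod_iD(x_i)\le0$.
\end{proof}

For a fixed graph $H$, write $C^A:=C_{\mu^A_H}$ and $D^A_u(x):=\mu_H^{A+u}(\tau_x)-\mu_H^A(\tau_x)$. By~\eqref{eq:C=D}, we have $D^A_u(x)=C^A(x,u)/\mu^A_H(\tau_u)$. Lemma~\ref{lem:ghs}, \eqref{eq:T=C} and~\eqref{eq:mono} thus imply that
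\begin{equation}\label{eq:decr}
C^A(x,u)\ \text{and}\ D^A_u(x)\ \text{are non-negative and non-increasing in $A$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:subadd}]
Order $B$ arbitrarily. By~\eqref{eq:red} and~\eqref{eq:decr},
\[
\tfrac{q-1}q\big(m_x(A\cup B)-m_x(A)\big)=\sum_{u\in B}D_u^{A\cup B_{<u}}(x)\le\sum_{u\in B}D_u^{B_{<u}}(x)=\tfrac{q-1}q\,m_x(B).\qedhere
\]
\end{proof}

\subsection{A planar refinement}\label{subsec:planar}
Let $a$ be a vertex of~$H$, let $W\not\ni a$ be a set of vertices, and let $x,u\notin W+a$ be two vertices, possibly equal. We say that $(H;a,W;x,u)$ is \emph{interlaced} if $H$ can be drawn in a closed disc, with $a$ on the boundary circle and the rest of $H$ in the interior, in such a way that:
\begin{itemize}
\item there are points $x^*,u^*,w^*$ on the circle such that $x^*,a,u^*,w^*$ are distinct and appear in this cyclic order;
\item auxiliary edges $xx^*$, $uu^*$, and $ww^*$ for all $w\in W$, can be added inside the disc without creating crossings.
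\end{itemize}
In this situation the monotonicity of covariances in~\eqref{eq:decr} can be improved by an explicit factor.

\begin{lemma}\label{lem:planar}
If $(H;a,W;x,u)$ is interlaced, then
\begin{equation}\label{eq:planar}
\mu^{\{a\}}_H(\tau_W)\cdot C^{W+a}(x,u)\,\le\,\mu_{H-a}(\tau_W)\cdot C^{\{a\}}(x,u).
\end{equation}
\end{lemma}

\begin{proof}
Note that~\eqref{eq:planar} also holds whenever $x$ or $u$ belongs to $W+a$, since its left-hand side then vanishes. We use induction on the number of edges. If $a$ is isolated, then the two prefactors are equal and the claim follows from~\eqref{eq:decr}.

Otherwise, the edges at $a$ are linearly ordered by the drawing. Let $e=ay$ be the one next to the boundary arc that goes from $a$ to~$u^*$. Set
\[
\mu:=\mu^{\{a\}}_{H-e},\qquad\nu:=\mu_{H-e}^{\{a,y\}},\qquad N:=\mu_H^{\{a\}}(\tau_W),\qquad N_0:=\mu_{H-a}(\tau_W).
\]
Let $\tilde\mu$ and $\tilde\nu$ be the laws $\mu$ and $\nu$ conditioned on $\tau_W=1$. We claim that
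\begin{align}
\mu(\tau_W)\,C_{\tilde\mu}(x,u)&\le N_0\,C_\mu(x,u),\label{eq:i}\\
\nu(\tau_W)\,C_{\tilde\nu}(x,u)&\le N_0\,C_\nu(x,u),\label{eq:ii}\\
\mu(\tau_W)\,C_{\tilde\mu}(x,y)&\le N_0\,C_\mu(x,y).\label{eq:iii}
\end{align}

The estimate~\eqref{eq:i} is the induction hypothesis for $(H-e;a,W;x,u)$.

To prove~\eqref{eq:ii}, suppose first that $y\notin W$. Contracting $e$ into $a$ turns $\nu$ into $\mu^{\{a\}}_{H/e}$. It preserves interlacing, except in the trivial case $y\in\{x,u\}$. The induction hypothesis therefore gives~\eqref{eq:ii} with $\mu_{H-a-y}(\tau_W)$ in place of~$N_0$, and this number is at most $N_0$ by~\eqref{eq:mono}. If $y\in W$, then the path formed by $e$ and $yw^*$ separates $x^*$ from $u^*$ in the disc. So $x$ and $u$ lie in different components of $H-a-y$, and $C_{\tilde\nu}(x,u)=0$.

To prove~\eqref{eq:iii}, we may assume that $y\notin W$. By the choice of~$e$, we can detach this edge from $a$ and slide its end a little along the circle towards~$u^*$, to a point~$y^*$. After erasing $uu^*$, this drawing shows that $(H-e;a,W;x,y)$ is interlaced. Hence the induction hypothesis applies.

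We now combine the three estimates. By~\eqref{eq:mix}, $\mu_H^{\{a\}}=(1-\alpha)\mu+\alpha\nu$ with $\alpha=(1-\alpha)v_e\mu(\tau_y)$. Conditioning on $\tau_W=1$ gives $\mu_H^{W+a}=(1-\tilde\alpha)\tilde\mu+\tilde\alpha\tilde\nu$, where
\[
N(1-\tilde\alpha)=(1-\alpha)\,\mu(\tau_W),\qquad N\tilde\alpha=\alpha\,\nu(\tau_W).
\]
It follows that $\tilde\alpha=(1-\tilde\alpha)v_e\tilde\mu(\tau_y)$, and hence $\tilde\alpha\ge\alpha$ by~\eqref{eq:mono}.

Put $D(u):=\nu(\tau_u)-\mu(\tau_u)$ and $\tilde D(u):=\tilde\nu(\tau_u)-\tilde\mu(\tau_u)$. By~\eqref{eq:decr}, we have $0\le\tilde D(u)\le D(u)$. The identities~\eqref{eq:Cmix} and~\eqref{eq:C=D} give
\begin{align*}
N\,C^{W+a}(x,u)&=(1-\alpha)\,\mu(\tau_W)\,C_{\tilde\mu}(x,u)+\alpha\,\nu(\tau_W)\,C_{\tilde\nu}(x,u)\\
&\qquad+(1-\alpha)(1-\tilde\alpha)\,v_e\,\mu(\tau_W)\,C_{\tilde\mu}(x,y)\,\tilde D(u),\\
C^{\{a\}}(x,u)&=(1-\alpha)\,C_\mu(x,u)+\alpha\,C_\nu(x,u)+(1-\alpha)^2\,v_e\,C_\mu(x,y)\,D(u).
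\end{align*}
Comparing these two sums term by term with the help of~\eqref{eq:i}--\eqref{eq:iii}, we obtain~\eqref{eq:planar}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:screen}}\label{subsec:screen}
Fix $u\in U$, and put $A:=U_{<u}\cup V_{<u}$ and $W:=V_{>u}$. Both $V_{<u}$ and $W$ are non-empty because $\beta>0$.

We first estimate the ratio of the prefactors in~\eqref{eq:planar}. Let $k:=k(W,V_{<u})$, and let $I$ be the indicator of the event $V_{<u}\leftrightarrow W$. Then $k(W,\varnothing)\ge k+I$. The density of $\PP^V_H$ with respect to $\PP^{V_{<u}}_H$ is $q^{-k}/\mu_H^{V_{<u}}(\tau_W)$. Since $q^{-k(W,\varnothing)}$ is increasing in~$\omega$, \eqref{eq:red} and~\eqref{eq:mono} give
\[
\mu_{H-A}(\tau_W)\le\E_H^{V_{<u}}\big[q^{-k(W,\varnothing)}\big]\le\mu_H^{V_{<u}}(\tau_W)\,\E^V_H\big[q^{-I}\big]\le\big(1-\tfrac{q-1}q\beta\big)\,\mu^A_H(\tau_W).
\]

The set $A$ lies on one of the two boundary arcs between $x$ and~$u$, and $W$ lies on the other. Enlarge the disc, join all vertices of $A$ to one point $a$ of the new boundary circle, and contract the new edges. This shows that $(H/A;a,W;x,u)$ is interlaced. Lemma~\ref{lem:planar} now yields
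\[
C^{A\cup W}(x,u)\le\big(1-\tfrac{q-1}q\beta\big)\,C^A(x,u).
\]
Divide the left-hand side by $\mu_H^{A\cup W}(\tau_u)$, and the right-hand side by $\mu^A_H(\tau_u)$, which is not larger. Using also~\eqref{eq:decr}, we get
\[
D_u^{V\cup U_{<u}}(x)\le\big(1-\tfrac{q-1}q\beta\big)\,D^A_u(x)\le\big(1-\tfrac{q-1}q\beta\big)\,D_u^{U_{<u}}(x).
\]
When summed over $u\in U$, both sides telescope. By~\eqref{eq:red}, the result is the inequality $m_x(U\cup V)-m_x(V)\le(1-\frac{q-1}q\beta)\,m_x(U)$. \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

Fix $q>2$. We place a binary tree above a fully open half-plane. The half-plane wires the leaves of the tree, and this produces circuits on all scales. Once the half-plane is cut off by a free boundary, the tree becomes subcritical.

\subsection{Construction of the graph}
Give all edges of a binary tree of depth $k$ the weight~$p$, and let $\theta:=p/(p+q(1-p))$. Let $m_k$ be the probability that the root is connected to the leaves when the leaves are wired. The series and parallel laws~\cite{Gri} give $m_0=1$ and
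\[
m_{k+1}=\psi(\theta m_k),\qquad\text{where}\quad\psi(t):=\frac{2t+(q-2)t^2}{1+(q-1)t^2}.
\]
The function $\psi$ increases from $0$ to $1$ on $[0;1]$. Since $q>2$, there is $t\in(0;1)$ with $\psi(t)>2t$. Choose $p$ so that $\theta=t/\psi(t)$. By induction on~$k$,
\begin{equation}\label{eq:tree}
m_k\ge\psi(t)>0\ \ \text{for all $k$,}\qquad\text{while}\quad\theta<\tfrac12.
\end{equation}

Let $J:=2^{20}$. Draw the grid $J^{-1}\Z^2$ in the half-plane $\{\Im z\le1\}$, and the grid $2^kJ^{-1}\Z^2$ in each strip $\{2^k\le\Im z\le2^{k+1}\}$, $k\ge0$. Let $G$ be the union of these grids, and set
\[
\delta(z):=10^{-3}\max\{\Im z,1\}.
\]
Call the points $o_{k,j}:=2^k(j+\frac12+i)$, where $k\ge0$ and $j\in\Z$, \emph{nodes}. Join $o_{k+1,j}$ to each of $o_{k,2j}$ and $o_{k,2j+1}$ by the path of $G$ that goes first horizontally and then down. These paths, called \emph{links}, have $\frac32J$ edges each and meet only at nodes. The links below $o_{k,j}$ form a binary tree of depth $k$ whose leaves lie on the line $\Im z=1$.

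The weights are as follows. All edges in $\{\Im z\le1\}$ have weight~$1$. In each link one edge, called \emph{strong}, has weight~$p$, and the others have weight~$1$. All remaining edges are \emph{weak} and have a small weight $\varepsilon\in(0;p)$, to be chosen below.

\subsection{Circuits}
We check that for each $\varepsilon>0$ the assumption \RSW\ holds with some $\rho>0$. Let $r\ge\delta(z)$. Inside $B(z,r)$ all grids have mesh at most $1001r/J<10^{-3}r$.

Let $\Gamma$ be the boundary of an axis-parallel square centered at~$z$, with half-side $0.55r$ or $0.65r$. We choose the half-side so that the horizontal sides of $\Gamma$ are at distance at least $\frac1{20}r$ from the line $\Im z=1$. The open $\frac1{20}r$-neighborhood of $\Gamma$ lies in $\Ann(z,r)$.

If $\Gamma$ is below this line, it is followed by a circuit of edges of weight~$1$. If $\Gamma$ is above the line, or if $r\le100$, it is followed by a circuit with a bounded number of edges. Each of these is open with conditional probability at least $\varepsilon/q$.

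In the remaining case $r>100$ and $\Gamma$ crosses the line at two points. Take $k\ge0$ with $\frac1{200}r<2^k\le\frac1{100}r$, and for each crossing point take the nearest node $o_{k,j}$. The trees below these two nodes lie in the annulus, and the leaves of each tree are wired by the edges of the line. By~\eqref{eq:tree}, each of the two nodes is connected to the line through its tree with probability at least~$\psi(t)$.

The two nodes are also joined by a path with a bounded number of edges that follows the upper part of $\Gamma$ at height at least~$2^k$. Below the line, the circuit is closed up by edges of weight~$1$. The FKG inequality gives the required lower bound.

\subsection{A free boundary that is not reached}
Let $R:=2^n$ and $z_n:=i(1+R)$; the point $z_n$ plays the role of the origin. Let
\[
\cD:=\{z:\ |\Re z|<10R,\ 1<\Im z<1+10R\}.
\]
Then $\dist(z_n,\partial\cD)=R>50\,\delta(z_n)$. All vertices of $\partial^\delta\cD\cap B(z_n,3R)$ have height at most~$\frac{10}9$.

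Let $H$ be the graph in $\cD\cap B(z_n,3R)$ with all edges of weight $1$ contracted. Its degrees are at most $\Delta:=20J$, and its strong edges form a forest with degrees at most~$3$. The disc $B(z_n,\frac12R)$ contains a bounded number of vertices. The number of vertices of $H$ on any path from this disc to $\partial^\delta\cD$ grows at least linearly in~$n$. It is therefore enough to show that the number of vertices $|\cC|$ in the cluster $\cC$ of a given vertex of $H$ has an exponential tail, uniformly in~$n$.

Let $\mathbf P_\eta$ be Bernoulli percolation on $H$ with parameter $\theta$ on strong edges and $\eta$ on weak ones. Take $\eta:=\varepsilon/(\varepsilon+q(1-\varepsilon))$. Then $\PP_H(\omega)$ is proportional to $\mathbf P_\eta(\omega)\,q^{c(\omega)}$, where $c(\omega)$ is the number of independent cycles of~$\omega$. Let $C$ be a possible value of the cluster, viewed as a subgraph. Since the strong edges form a forest, $c(C)$ is at most the number of weak edges in~$C$. As $c$ is increasing,
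\[
\PP_H[\cC=C]=\mathbf P_\eta[\cC=C]\;q^{c(C)}\,\frac{\mathbf E_\eta[q^{c(\omega|_{H-C})}]}{\mathbf E_\eta[q^{c(\omega)}]}\,\le\,(1-q\eta)^{-\Delta|C|}\;\mathbf P_{q\eta}[\cC=C].
\]

Under $\mathbf P_{q\eta}$, the size $|\cC|$ is dominated by the total progeny of a Galton--Watson process with two ancestors and offspring law $\mathrm{Bin}(2,\theta)+2\,\mathrm{Bin}(\Delta,q\eta)$. Indeed, a vertex reached by a strong edge has at most two further strong edges. Any other vertex has at most three, and we count it as two individuals.

Since $2\theta<1$, this process is subcritical for small~$\eta$. By monotonicity in~$\eta$, there are $c_1,c_2>0$ such that $\mathbf P_{q\eta}[|\cC|\ge N]\le c_1e^{-c_2N}$ for all $N$ and all small~$\eta$. Choose $\varepsilon$ so small that, in addition, $(1-q\eta)^{-\Delta}\le e^{c_2/2}$. Then $\PP_H[|\cC|=N]\le c_1e^{-c_2N/2}$. Hence the probability in~\eqref{eq:main} tends to zero as $n\to\infty$. \qed

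\appendix
\section{Two geometric lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:chains}]
(i) Since $\rho>0$, the annulus $\Ann(z,\delta(z))$ contains a circuit of $G$ surrounding~$z$. An edge containing $z$ is not a part of this circuit and cannot cross it.

(ii) The discs $B(z,\frac12s)$ and $B(z',\frac12s')$ overlap, so the interiors of the two circuits overlap. Neither interior contains the other, because $B(z,\frac12s)\not\subset B(z',s')$ and $B(z',\frac12s')\not\subset B(z,s)$. Hence the circuits intersect.

(iii) Let $z_0$ be the starting point of~$\gamma$, and let $z_{k+1}$ be the first point after $z_k$ at distance $\frac34s(z_k)$ from it. This produces at most $1+2|\gamma|/t$ points. By the FKG inequality, all the events $\Circ(z_k,s(z_k))$ occur together with at least the stated probability. By~(ii), the corresponding circuits belong to one cluster. Each $z\in\gamma$ is within $\frac34s(z_k)$ of some~$z_k$, and then $B(z_k,s(z_k))\subset B(z,2s(z))$.
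\end{proof}

\begin{lemma}\label{lem:conformal}
For each $M\ge1$ there is $K=K(M)$ with the following property. In each quad with $\mathrm{EL}_\cD[(ab),(cd)]=M$ one can find a curve $\gamma$ with endpoints $z_1,z_2$, and a number $\ell>0$, such that:
\begin{itemize}
\item $|\gamma|\le K\ell$, and $\ell\le\dd\le K\ell$ on~$\gamma$;
\item each curve going from $z_1$ to $\partial\cD$ in $\cD\cap B(z_1,7\dd(z_1))$ ends on $(ab)$, and the same holds for $z_2$ and~$(cd)$.
\end{itemize}
\end{lemma}

\begin{proof}
All constants below depend on $M$ only. Let $\Phi$ map $\cR:=(0;\frac1M)\times(0;1)$ conformally onto~$\cD$, sending the bottom side to $(ab)$ and the top side to~$(cd)$. Let $\zeta_0$ be the center of~$\cR$. After a similarity, we may assume that $\Phi(\zeta_0)=0$ and $\Phi'(\zeta_0)=1$. By Koebe's theorems, the univalent maps of $\cR$ normalized in this way form a compact family, and $\dd(\Phi(\zeta))$ is comparable to $|\Phi'(\zeta)|\dist(\zeta,\partial\cR)$.

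First, there is $\eta_0>0$ such that each curve of diameter at least $\frac1{3M}$ in $\cR$ has an image of diameter at least~$\eta_0$. Indeed, suppose that the image has a small diameter~$\eta$. If it is at distance at least $\sqrt\eta$ from~$\partial\cD$, then the curve itself has diameter $O(\sqrt\eta)$ by the distortion theorem, a contradiction. Otherwise, by the Beurling estimate, Brownian motion started at $\Phi(\zeta_0)$ hits the image before leaving $\cD$ with probability $O(\eta^{1/4})$. This is again a contradiction, since the corresponding probability in $\cR$ is bounded from below.

Let $\cR_1:=(\frac1{3M};\frac2{3M})\times(0;\frac12)$. For each map in the family, the infimum of $|\Phi'(\zeta)|\Im\zeta$ over $\cR_1$ is zero. If it were not, the holomorphic function $1/\Phi'$ would tend to zero on a boundary segment and hence vanish identically. By compactness, there is a finite subset of $\cR_1$, independent of~$\Phi$, that contains a point $\zeta_1$ with $\dd(\Phi(\zeta_1))<\frac1{14}\eta_0$. Choose $\zeta_2$ in the same way in the upper half of~$\cR$.

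Set $z_i:=\Phi(\zeta_i)$ and $\gamma:=\Phi([\zeta_1;\zeta_2])$. The first property follows from compactness. The second holds because each curve in $\cR$ that goes from $\zeta_1$ to a side other than the bottom one has diameter at least~$\frac1{3M}$, and similarly for~$\zeta_2$.
\end{proof}

\end{document}
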